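\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\prs}{\mathfrak p^{\mathrm{rs}}}

\begin{document}

\title{Calabi--Yau varieties in affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\mathfrak g$ be the Lie algebra of a connected complex reductive group $G$, and let $X=G(F)/G(\mathcal O)$ be the affine Grassmannian, where $F=\mathbf C((\epsilon))$ and $\mathcal O=\mathbf C[[\epsilon]]$. To a regular semisimple $u\in\mathfrak g(F)$ Kazhdan and Lusztig \cite{KL} attach the affine Springer fiber
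\[
X^u=\{g\in X:\Ad(g^{-1})(u)\in\mathfrak g(\mathcal O)\}.
\]
When the residue field is finite, counting its points computes an orbital integral.

The regular points of $X^u$ are well understood. They form one orbit under the centralizer of $u$ \cite{Bez}, and for split $u$ Goresky, Kottwitz and MacPherson \cite{GKM1} recognize them as the points at which Arthur's convex hull is as large as possible. The fiber as a whole is more complicated. For equivalued $u$ the same authors \cite{GKM2} pave it by affine bundles over Hessenberg varieties, and the question becomes what cohomology these varieties can have.

Bernstein and Kazhdan, in the appendix to \cite{KL}, found an elliptic curve in a fiber for $Sp(6)$. Hales found hyperelliptic curves in the subregular germs of classical groups \cite{H1}, and proposed that computing an orbital integral should mean finding its motive \cite{H2}. Further families worked out in \cite{T1} and \cite{CVX2} are again governed by hyperelliptic curves, while for tame elements of $GL(n)$ no curves are needed \cite{KT}. It has been conjectured that hyperelliptic curves account for all orbital integrals on classical groups; see Tsai \cite[\S4]{T2}.

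In this paper we show that curves do not suffice, and that \emph{no class of varieties of bounded dimension} can take their place. Here is the result for symplectic groups. The general statement, which includes orthogonal groups, is Theorem \ref{main}. Let
\[
r\ge4,\qquad n=\binom r2,\qquad d=\binom r3,\qquad
u=\epsilon^2\begin{bmatrix}0&c\\ \epsilon b&0\end{bmatrix}\in\mathfrak{sp}(2n,F),
\]
where $b,c$ are general symmetric complex matrices. Then one piece of $X^u$ fibers over a $d$-dimensional variety with trivial canonical bundle. (For $r=3$ the same construction gives the curve of Bernstein and Kazhdan.) For very general $b,c$ the Hodge structure $H^*(X^u)$ is not in the tensor category generated by the varieties of dimension at most $d-2$. For $b,c$ rational and outside a thin set, the $p$-adic orbital integral of the unit element at $u$, viewed as a function of $p$, is not a polynomial in point counts of such varieties. Thus curves and surfaces already fail for $Sp(12)$, and the dimension required in rank $n$ grows at least like $n^{3/2}$.

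Our varieties are defined in characteristic $0$, like the curves in all the examples above. The version of the conjecture stated as \cite[Conj.~4.7]{T2}, which arose from a discussion of Tsai with Yun, allows the curves to be chosen anew for each finite field. We make no claim about that form of it.

The proof rests on a dichotomy (Theorem \ref{dich}). For elements of half-integral valuation, an irreducible constituent of the stable part of the cohomology either comes from one of two hyperelliptic curves, or has the full symplectic or orthogonal group as its monodromy group. Several ingredients come from earlier work. Hecke algebras at $-1$ were found in this setting by Grinberg \cite{Gr} and by Chen, Vilonen and Xue \cite{CVX1}; we give a direct proof of the relation we need. Braid group actions on homogeneous fibers are studied in \cite{OY}, and Zariski closures in Hecke algebras with generic parameters in \cite{Ma}. In \ref{nodefect} we use the method of extremal generators of \cite{DP,PPR}, and in \ref{cycles} the familiar paving of a Steinberg variety \cite{CG}. The use of big monodromy to exclude abelian motives is due to Deligne \cite[\S7]{D2}.

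\section{Statements}
\subsection{Notation}\label{notation}
Except in Corollary \ref{cor}, $G$ is one of the split groups $Sp(2n)$, $SO(2n+1)$, $SO(2n)$, with $n$ even in the last case, and $n\ge5$. Let $A$ be the diagonal torus and $W$ the Weyl group. Put $x=\rho^\vee/2$, so that $\alpha(x)$ is half the height of the root $\alpha$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ is the sum of $\mathfrak a$ and the root spaces of even height, and $\mathfrak p$ is the sum of those of odd height. Let $K\subset G$ be the connected subgroup with Lie algebra $\mathfrak k$.

The exponents of $G$ are odd, so $\dim\mathfrak p-\dim\mathfrak k=n$ and the symmetric pair is split. We use the following facts from \cite{KR}. Let $\prs$ be the set of elements of $\mathfrak p$ that are regular semisimple in $\mathfrak g$. The centralizer $\mathfrak t$ in $\mathfrak g$ of any $\xi\in\prs$ lies in $\mathfrak p$, the stabilizer $I$ of $\xi$ in $K$ is finite, and $\prs$ is a fiber bundle over $\mathfrak t^{\mathrm{reg}}/W$ with fiber $K/I$.

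Fix a positive $s\in\frac12+\mathbf Z$. For $\xi=\sum\xi_\alpha\in\prs$ put
\begin{equation}\label{udef}
u=u(\xi)=\sum_\alpha\epsilon^{s-\alpha(x)}\xi_\alpha\in\mathfrak g(F).
\end{equation}
Over $\overline F$ this is conjugate to $\epsilon^s\xi$. It is regular semisimple with anisotropic centralizer, and all its root valuations equal $s$. The element in the introduction is conjugate to one of these, with $s=5/2$.

\subsection{Hessenberg varieties}\label{hess}
Let $y\in X_*(A)\otimes\mathbf R$ and $t\ge0$. Let $Q=Q_y$ be the parabolic subgroup of $K$ whose roots satisfy $\alpha(y)\ge0$, and let $\mathfrak v$ be the sum of the root spaces in $\mathfrak p$ with $\alpha(y)\ge-t$. Consider the projective morphism
\[
\pi:\mathcal Y=\{(kQ,\xi)\in K/Q\times\mathfrak p:\Ad(k^{-1})\xi\in\mathfrak v\}\to\mathfrak p .
\]
Its fiber over $\xi\in\prs$ is the \emph{Hessenberg variety} $Y_{y,t}(\xi)$. Identify $\mathfrak p$ with its dual by the Killing form. At $(kQ,\xi)$ the image of $d\pi$ is $[\mathfrak k,\xi]+\Ad(k)\mathfrak v$, and its annihilator is
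\begin{equation}\label{ann}
\{\eta\in\Ad(k)\mathfrak v^\perp:[\xi,\eta]=0\}.
\end{equation}
This is a linear space of nilpotent elements, because $\alpha(y)>0$ on $\mathfrak v^\perp$. Hence $\pi$ is smooth over $\prs$, and is either surjective or has no points over $\prs$.

\subsection{Review of the paving}\label{paving}
The parahoric subgroup attached to $x$ has reductive quotient $K$, and each of its orbits on $X$ contains a point $\lambda(\epsilon)^{-1}$ with $\lambda\in X_*(A)$. By \cite[\S3]{GKM2} the intersection of this orbit with $X^u$ is an iterated affine space bundle over
\[
Y_\lambda:=Y_{\lambda-x,s}(\xi).
\]
Its relative dimension $a_\lambda$ is given by a count of roots.

Only finitely many $Y_\lambda$ are non-empty. Indeed, choose simple roots for which $y=\lambda-x$ is dominant. If one of them has $\alpha(y)>s$, then $\mathfrak v$ lies in a proper parabolic subalgebra containing $\mathfrak a$. The Levi component of an element of $\mathfrak v\cap\prs$ would then be an element of $\prs$ commuting with a non-zero element of $\mathfrak a\subset\mathfrak k$, which is impossible. Since the pieces have pure cohomology, we get an isomorphism of Hodge structures
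\begin{equation}\label{coh}
H^i(X^u,\mathbf Q)\cong\bigoplus_\lambda H^{i-2a_\lambda}(Y_\lambda,\mathbf Q)(-a_\lambda),
\end{equation}
with one $\lambda$ for each orbit. Let $X^u_0$ be the part of $X^u$ in the neutral component of $X$. It corresponds to the $\lambda$ in the coroot lattice.

Now let $\xi\in\prs(\mathbf Q)$ and let $p$ be a large prime. Formula \eqref{udef} makes sense over $F_p=\mathbf Q_p$, with $\epsilon=p$, and over $F_p=\mathbf F_p((\epsilon))$. Give $G(\mathcal O_p)$ volume $1$ and put
\[
O_p(\xi)=\int_{G(F_p)}1_{\mathfrak g(\mathcal O_p)}(\Ad(g^{-1})u)\,dg .
\]
For both fields we have
\begin{equation}\label{count}
O_p(\xi)=\sum_\lambda p^{a_\lambda}\,\#Y_\lambda(\mathbf F_p).
\end{equation}
The reason is that the successive approximation in \cite[\S3]{GKM2} uses only the graded pieces of the Moy--Prasad filtration at $x$, which are $\mathfrak k(\mathbf F_p)$ and $\mathfrak p(\mathbf F_p)$ in both cases. Its first step produces $Y_\lambda(\mathbf F_p)$. Every later step is an inhomogeneous linear equation, whose linear part is surjective because no non-zero nilpotent element commutes with $\xi$.

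\subsection{Monodromy}\label{monodromy}
Let $Y=Y_{y,t}(\xi)$. The group $\pi_1(\prs)$ acts semisimply on $H^*(Y,\mathbf C)$ \cite[4.2.6]{D1}, and $\pi_1(K/I)$ acts through $I$. So on the \emph{stable part} $H^*(Y,\mathbf C)^I$ the action factors through $\pi_1(\mathfrak t^{\mathrm{reg}}/W)$, which is the braid group of $W$ \cite{Br}. Its standard generators $T_i$ are loops around the discriminant. In type $B$ or $C$ we number them $0,1,\dots,n-1$, the edge $(0,1)$ of the Coxeter graph being double. In type $D$ we number them $1,1',2,\dots,n-1$, with both $1$ and $1'$ joined to $2$.

Let $\pm t_1,\dots,\pm t_n$ be the eigenvalues of $\xi$, omitting the eigenvalue $0$ for $SO(2n+1)$, and put $\varphi(z)=\prod(z-t_i^2)$. We have the family of hyperelliptic curves $w^2=\varphi(z)$ and, in types $B$ and $C$, also the family $w^2=z\varphi(z)$. Their genus is at most $n/2$.

\begin{theorem}\label{dich}
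Let $D$ be an irreducible subrepresentation of the stable part of the cohomology of a Hessenberg variety. Then at least one of the following holds.
\begin{itemize}
\item[(i)] $D$ is isomorphic to the primitive part of $\bigwedge^jH^1(C)$, where $C$ is one of the curves above and $0\le j\le n/2$.
\item[(ii)] The Zariski closure of the monodromy in $GL(D)$ is $Sp(D)$ or $SO(D)$.
\end{itemize}
\end{theorem}

\subsection{Set-up for the main result}\label{setup}
For $k\ge1$ let $\mathcal C_k$ be the class of rational Hodge structures obtained from the cohomology of smooth projective varieties of dimension at most $k$ by direct sums, tensor products, duals and direct summands. Thus $\mathcal C_1$ consists of the Hodge structures of abelian type.

Now let $r\ge4$, $n=\binom r2$ and $d=\binom r3$. We define a dominant cocharacter $h\in X_*(A)$ by giving the dimension $e_a=e_{-a}$ of its weight space $E_a$ in the defining representation. The weights are the integers $a$ with $|a|\le m$, where
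\begin{align*}
m&=r-2,&(e_m,e_{m-1},\dots,e_0)&=(2,2,4,4,6,6,\dots)&&\text{for $Sp(2n)$, $SO(2n)$},\\
m&=r-1,&(e_m,e_{m-1},\dots,e_0)&=(1,1,3,3,5,5,\dots)&&\text{for $SO(2n+1)$}.
\end{align*}
The sum of all the $e_a$ is $2n$ in the first case and $2n+1$ in the second, as it should be. Put $Y(\xi)=Y_{h,1}(\xi)$.

\begin{theorem}\label{main}
Let $G$, $n$, $d$ be as above, let $s\ge5/2$, and let $\xi\in\prs$.
\begin{itemize}
\item[(a)] $Y(\xi)$ is a non-empty smooth projective variety of dimension $d$ with trivial canonical bundle. One of the varieties $Y_\lambda$ in the paving of $X^u_0$ is a bundle of flag varieties over $Y(\xi)$.
\item[(b)] There is an irreducible subrepresentation $D$ of $H^d(Y(\xi),\mathbf C)^I$ that contains a non-zero class of type $(d,0)$. Its monodromy is Zariski dense in $Sp(D)$ or $SO(D)$.
\item[(c)] For very general $\xi$, neither $H^*(X^u_0,\mathbf Q)$ nor $H^*(X^u,\mathbf Q)$ belongs to $\mathcal C_{d-2}$.
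\item[(d)] For all $\xi\in\prs(\mathbf Q)$ outside a thin set, there is no formula
\[
O_p(\xi)=P\bigl(\#Z_1(\mathbf F_{p^{f_1}}),\dots,\#Z_l(\mathbf F_{p^{f_l}})\bigr)
\]
valid for almost all $p$, in which the $Z_i$ are varieties over $\mathbf Q$ of dimension at most $d-2$, the $f_i$ are positive integers, and $P$ is a polynomial whose coefficients are rational functions of $p$ over $\mathbf Q$. There is none even for the primes that split completely in a given number field.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Every simple group of type $B_l$, $C_l$ or $D_l$ has an affine Springer fiber with a projective connected component whose cohomology lies in $\mathcal C_k$ only if
\[
k\ge\bigl(\tfrac{\sqrt2}{3}+o(1)\bigr)\,l^{3/2}\qquad(l\to\infty).
\]
Every simple group of rank at least $7$ that is not of type $A$ has one whose cohomology is not in $\mathcal C_2$, and so is not of abelian type.
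\end{corollary}

\section{Proofs}
\subsection{The case of $SL(2)$}\label{sl2}
We first show, by working in a slice of semisimple rank $1$, that on the stable part
\begin{equation}\label{quad}
(T_i-1)^2=0 .
\end{equation}
Let $\xi_0\in\mathfrak t$ be a point at which only one pair of roots $\pm\alpha$ vanishes. Its centralizer is $\ker\alpha\oplus\mathfrak{sl}(2)$. This meets $\mathfrak p$ in $\ker\alpha\oplus\mathbf Ce_+\oplus\mathbf Ce_-$, where $e_\pm$ are the nilpotent members of an $\mathfrak{sl}(2)$-triple. Let $S$ be a small bidisc of elements $\xi_0+ae_++be_-$. Such an element is regular semisimple when $ab\ne0$, and is then conjugate to $\xi_0+\sqrt{ab}\,\alpha^\vee$. So the loops $T_a$, $T_b$ around $a=0$ and $b=0$ have the same image in the braid group, and each $T_i$ is conjugate to such an image. It is therefore enough to prove that $(T_a-1)(T_b-1)=0$ on $H^*(Y)$.

Over a point of $S$ with $ab=0$, the space \eqref{ann} is a linear space of nilpotent elements commuting with $\xi_0$. It is therefore $0$, $\mathbf Ce_+$ or $\mathbf Ce_-$. Consequently $\pi$ is transverse to $S$, and $\mathcal Y_S=\pi^{-1}(S)$ is smooth. At a point where $(a,b):\mathcal Y_S\to S$ is not a submersion, exactly one of $da$, $db$ vanishes. If $a\ne0$ it can only be $db$, since $e_-$ does not commute with $e_+$. Similarly, if $b\neq0$ it can only be $da$.

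Let $Z_a$, $Z_b$ be the subsets of $\pi^{-1}(\xi_0)$ where $da$, $db$ vanish. They are compact and disjoint. Choose a smooth real function $\phi$ on $\mathcal Y_S$ that is $0$ near $Z_a$ and $1$ near $Z_b$. Choose a regular value $\kappa\in(0,1)$ of its restriction to the manifold $\pi^{-1}(\xi_0)\setminus(Z_a\cup Z_b)$, and put $U=\{\phi\le\kappa\}$ and $U'=\{\phi\ge\kappa\}$. After shrinking $S$, the common boundary of $U$ and $U'$ submerses onto $S$, and we have $db\ne0$ on $U$ and $da\ne0$ on $U'$. By Ehresmann's theorem $U$ is a fiber bundle over $\{a\ne0\}$, and $(U',\partial U')$ is a fiber bundle over $\{b\neq0\}$. In the exact sequence
\[
H^*(Y\cap U',Y\cap\partial U')\to H^*(Y)\to H^*(Y\cap U)
\]
of local systems on $\{ab\ne0\}$, the loop $T_a$ therefore acts trivially on the first term and $T_b$ acts trivially on the last. This proves \eqref{quad}.

\subsection{Modules for the Hecke algebra}\label{hecke}
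Let $D$ be as in Theorem \ref{dich}. By \eqref{quad} the elements $-T_i$ make $D$ a simple module for the Iwahori--Hecke algebra of $W$ at $q=-1$. The decomposition matrix of this algebra is unitriangular \cite{Ge}, so the character of $D$ is an integral combination of specializations of generic characters. In types $B$ and $D$ the latter take values in $\mathbf Z[q]$ on the standard basis \cite[\S9.3]{GP}. Hence $D$ has a rational character, and $\overline D\cong D$. A polarization gives $\overline D\cong D^*$, so $D$ is self-dual.

The trivial representation falls under (i), so assume that $D$ is non-trivial. Put $N_i=T_i-1=\log T_i$. The Zariski closure $M$ of the monodromy is connected, and its Lie algebra $\mathfrak m$ is generated by the $N_i$. Being irreducible and traceless, $\mathfrak m$ is semisimple, and $D$ is a tensor product of representations of the simple factors. Since $N_i^2=0$, each $N_i$ lies in a single factor. The $N_i$ with $i\neq0$ are conjugate under $M$, and $N_0$ alone cannot generate a simple factor. So $\mathfrak m$ is simple, and $N_i\ne0$ for $i\ne0$.

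Let $(i,j)$ be an edge. Put $c=1$ if it is simple and $c=2$ if it is double. The operator $\omega=N_iN_j+N_jN_i$ commutes with $N_i$ and $N_j$, and $[N_i,N_j]^2=\omega^2$. The braid relation says
\[
(\omega+1)(N_i-N_j)=0\quad(c=1),\qquad(\omega+2)[N_i,N_j]=0\quad(c=2).
\]
In both cases $(\omega+c)\omega^2=0$. Thus $D=D'\oplus D''$, where $\omega=-c$ on $D'$, while on $D''$ the operators $N_i,N_j$ commute, and are equal if $c=1$. Write accordingly
\[
N_i=e+\zeta,\qquad N_j=f+\zeta',
\]
with $e,f$ supported on $D'$ and $\zeta,\zeta'$ on $D''$. Then $efe=-ce$ and $fef=-cf$, so
\begin{equation}\label{ext}
[N_i,[N_i,N_j]]=2ce .
\end{equation}
Hence $e,f,\zeta,\zeta'$ are nilpotent elements of $\mathfrak m$. If $D'\ne0$, then $e,f$ generate a copy $\mathfrak s$ of $\mathfrak{sl}(2)$ commuting with $\zeta$ and $\zeta'$.

All simple edges are conjugate in the braid group. If they had $D'=0$, then the $N_i$ with $i\ne0$ would all be equal and $\mathfrak m$ would be abelian. If the double edge has $D'=0$, then $N_0$ is central and so is zero; in that case we delete the vertex $0$. Thus we may assume that $D'\neq0$ for every edge. We call the edge \emph{defective at $i$} if $\zeta\ne0$. By \eqref{ext} this cannot happen when $N_i$ is a long root vector, since then $[N_i,[N_i,\mathfrak m]]=\mathbf CN_i$.

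\subsection{Elements of square zero}
We need the following form of a well-known classification.

\begin{lemma}\label{square}
Let $\mathfrak m\subset\End D$ be an irreducible simple Lie algebra other than $\mathfrak{sl}(D)$, $\mathfrak{sp}(D)$, $\mathfrak{so}(D)$. Then either every non-zero $N\in\mathfrak m$ with $N^2=0$ is a long root vector, or $\mathfrak m\cong\mathfrak{so}(V)$ with $\dim V\geq7$ and every such $N$ has rank $2$ on $V$.
\end{lemma}
\begin{proof}
Let $H$ be the neutral element of a triple through $N$, conjugated so as to be dominant. Let $\varpi$ be the highest weight of $D$ and $\beta$ the highest root. Since $N^2=0$ we have $\varpi(H)=1$. As $H$ is a non-zero dominant element of the coroot lattice, $H-\beta^\vee$ is a sum of positive coroots. Hence $\varpi(\beta^\vee)=1$, and $\varpi$ is fundamental. If $H=\beta^\vee$, then $N$ is a long root vector.

In the exceptional types, $\varpi(\beta^\vee)=1$ leaves the representations of dimensions $7$, $26$, $27$, $56$ of $G_2$, $F_4$, $E_6$, $E_7$. Up to symmetry, the coefficients of $\varpi$ in the simple roots are
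\[
(2,1),\quad(1,2,3,2),\quad\tfrac13(4,3,5,6,4,2),\quad\tfrac12(2,3,4,6,5,4,3).
\]
In each case only one dominant coweight satisfies $\varpi(H)=1$, so $H=\beta^\vee$.

In the classical types let $H_1\ge H_2\ge\cdots$ be the eigenvalues of $H$ on the defining representation $V$. They are integers, symmetric about $0$. For $\mathfrak{sl}(V)$ and $\mathfrak{sp}(V)$ we may assume, dualizing if necessary, that $\varpi=\varpi_j$ with $2\le j\le\frac12\dim V$. Then $H_1+\dots+H_j=1$, so $H=\beta^\vee$. There remain the spin and half-spin representations of $\mathfrak{so}(V)$ of rank $l$, with $\dim V=7$ or $\dim V\ge9$. Here $H_1+\dots+H_{l-1}\pm H_l=2$, and the minus sign occurs only for $l\ge5$. This forces $(H_1,\dots,H_l)=(1,1,0,\dots,0)$ or $(2,0,\dots,0)$. So $N$ has Jordan type $(2,2,1,\dots,1)$ or $(3,1,\dots,1)$ on $V$.
\end{proof}

\subsection{Proof of Theorem \ref{dich} when no edge is defective}\label{nodefect}
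We show that (i) holds in this case. We have $N_iN_jN_i=-cN_i$ for all adjacent $i,j$, and so
\begin{equation}\label{serre}
[N_i,[N_i,N_j]]=2cN_i\quad\text{($i,j$ adjacent)},\qquad[N_i,N_j]=0\quad\text{(otherwise)}.
\end{equation}
Filter a Lie algebra with such generators by bracket length. The associated graded algebra satisfies the Serre relations for the underlying simply laced graph. So the algebra is spanned by iterated brackets, one for each positive root $\gamma$ of that graph. For non-simple $\gamma$ the bracket may be taken to begin with any $N_i$ for which $\gamma-\alpha_i$ is a root.

In type $D$ we claim that $\delta=N_1-N_{1'}$ is zero. It is enough to see that $\delta$ is orthogonal to these brackets for the trace form. It commutes with $N_i$ for $i\ne2$, so it is orthogonal to such an $N_i$ and to every bracket beginning with it. It is orthogonal to $N_2$, because $-N_2N_1$ and $-N_2N_{1'}$ are idempotents with the same image. The only other root whose bracket must begin with $N_2$ is $\alpha_1+\alpha_{1'}+2\alpha_2+\alpha_3$. Its bracket is $[N_2,[N_1,R]]$ with $R=[N_{1'},[N_3,N_2]]$, and
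\[
\tr(N_1[N_2,[N_1,R]])=-\tr([N_1,[N_1,N_2]]R)=-2\tr(N_1R)=0 .
\]
The same holds with $1$ and $1'$ exchanged, which proves the claim.

So in all types $\mathfrak m$ is generated by a chain of $l$ elements, where $l=n$ if $N_0$ is present and non-zero, and $l=n-1$ otherwise. Let $\mathfrak l$ be the Lie algebra defined by the relations \eqref{serre} for this chain; then $\dim\mathfrak l\le l(l+1)/2$. Let $\Omega$ be a vector space with basis $b_i$ and an alternating form such that $\langle b_i,b_{i+1}\rangle=\sqrt c$ and non-adjacent basis vectors are orthogonal. The assignment $N_i\mapsto b_i^2/2$ maps $\mathfrak l$ to $\Sym^2\Omega$ with its Poisson bracket. This map is onto, since $\{b_{j+1}^2,b_ib_j\}$ is a non-zero multiple of $b_ib_{j+1}$ for $i\le j$. Comparing dimensions,
\begin{equation}\label{sym}
\mathfrak l\cong\Sym^2\Omega .
\end{equation}
Therefore $\mathfrak l$ has just one simple quotient, the symplectic algebra of $\Omega$ modulo its radical.

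Let $C$ be the curve $w^2=z\varphi(z)$ if $l=n$, and $w^2=\varphi(z)$ if $l=n-1$. By the Picard--Lefschetz formula, the $l$ generators act on $H^1(C)$ by transvections in a chain of vanishing cycles spanning $H^1(C)$. On the second curve $T_0$ acts trivially in types $B$ and $C$, and $T_1$, $T_{1'}$ act in the same way in type $D$. The logarithms have rank $1$, so no edge is defective for $H^1(C)$, and they generate $\mathfrak{sp}(H^1(C))$. Thus there is an isomorphism $\mathfrak m\cong\mathfrak{sp}(H^1(C))$ matching the $N_i$. A long root vector has square zero on $D$, so $D$ is a fundamental representation. Since $T_i=\exp N_i$, this is (i).

\subsection{End of the proof of Theorem \ref{dich}}
Suppose that some edge is defective and that (ii) fails. As $D$ is self-dual, Lemma \ref{square} applies. It shows that $\mathfrak m=\mathfrak{so}(V)$ and that every $N_i$ has rank $2$ on $V$. We will contradict the irreducibility of $V$. In this subsection all operators act on $V$.

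Let $(i,j)$ be defective at $i$. Write $V=\bigoplus S_k\otimes B_k$, where $S_k$ is the irreducible $\mathfrak s$-module of dimension $k+1$, so that $\zeta,\zeta'$ act on the $B_k$. The rank of $N_i=e+\zeta$ on $S_k\otimes B_k$ is at least $k\dim B_k$, and $B_1$ is symplectic. If $B_2\neq0$, then $\dim B_2=1$ and the bound on the rank forces $\zeta=0$. So $V=S_1\otimes B_1\oplus B_0$ with $\dim B_1=2$, and $\zeta$ is zero on $B_0$ and non-zero on $B_1$. Therefore $N_i^2=2e\otimes\zeta$ has rank $1$. Let $v_i$ span its image. The commuting nilpotent operators $\zeta,\zeta'$ kill the plane $S_1\otimes\zeta B_1$, which contains $v_i$, so $N_i,N_j$ act on this plane as $e,f$. We obtain:
\begin{itemize}
\item[(1)] $N_j^2v_i=0$ and $N_iN_jv_i=-cv_i$.
\item[(2)] If the edge is also defective at $j$, then $N_jv_i\in\mathbf Cv_j$.
\item[(3)] $N_j$ is injective on $\im N_i$.
\item[(4)] Every $N_k$ that commutes with $N_i$ kills $v_i$.
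\end{itemize}
For (2), note that $\zeta B_1=\zeta'B_1$. For (3), note that $N_iN_j$ has the eigenvalue $-c$ with multiplicity $2$. Statement (4) holds because $N_k$ is nilpotent and preserves the line $\mathbf Cv_i$.

Suppose first that the simple edges are defective, necessarily at both ends. By (2) and (4), the span of the $v_i$ with $i\ne0$ is stable under the $N_i$ with $i\neq0$, and is killed by $N_1^2$. This is a contradiction unless the vertex $0$ is present.

In that case the edge $(1,0)$ is defective at $1$. For otherwise $N_1$, whose Jordan type is $(3,1,\dots,1)$, lies in the algebra $\mathfrak s$ of that edge. Then $V$ is the sum of $S_2$ and a trivial module, and $N_0v_1$ is a non-zero vector in $\im N_1$. But $N_2N_0v_1=N_0N_2v_1\in\mathbf CN_0v_2=0$, contradicting (3). Now adjoin $N_0v_1$ to our span. By (1) we have $N_0^2v_1=0$ and $N_1N_0v_1\in\mathbf Cv_1$. For $i\ge2$ we have $N_0v_i=0$ and $N_iN_0v_1=N_0N_iv_1=0$. So the enlarged span is $\mathfrak m$-stable and is killed by $N_1^2$, a contradiction.

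Suppose next that the simple edges are not defective, so that $(0,1)$ is. By \eqref{sym} the elements $N_1,\dots,N_4$ generate a copy of $\mathfrak{sp}(4)$ in which $N_1$ is a long root vector. The neutral element of a triple through $N_1$ thus has an odd eigenvalue on $\mathfrak{so}(V)$, and hence on $V$. So $N_1$ has Jordan type $(2,2,1,\dots,1)$. It follows that $N_i^2=0$ for $i\geq1$, that the edge $(0,1)$ is defective at $0$, and that $N_iN_{i\pm1}N_i=-N_i$ along the simple edges.

Put $w_0=v_0$ and $w_i=N_iw_{i-1}$ for $1\le i\le n-1$. These relations, together with (1) and (4), show that $N_iw_{i+1}$ is a multiple of $w_i$ and that $N_jw_i=0$ for $j\neq i\pm1$. So the span of the $w_i$ is $\mathfrak m$-stable and is killed by $N_0^2$. This contradiction completes the proof of Theorem \ref{dich}.

\subsection{Invariant classes are algebraic}\label{cycles}
To combine monodromy with Hodge theory we must exclude constant non-Tate factors in the cohomology.

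\begin{lemma}\label{alg}
For every Hessenberg variety $Y$, the endomorphisms of $H^i(Y,\mathbf Q)$ that commute with $\pi_1(\prs)$ are induced by algebraic correspondences.
\end{lemma}
\begin{proof}
Let $Z=\mathcal Y\times_{\mathfrak p}\mathcal Y$ and project it to the first copy of $K/Q$. Over a Schubert cell, $Z$ is the product of that cell with
\[
\{(kQ,\xi):\xi\in\mathfrak v\cap\Ad(k)\mathfrak v\},
\]
and this variety is a vector bundle over each Schubert cell of the second copy. So $Z$ is paved by affine spaces, and its Borel--Moore homology is spanned by algebraic cycles.

Let $Z^{\mathrm{rs}}$ be the part of $Z$ over $\prs$. Restriction to an open subset is surjective on the lowest weight part of Borel--Moore homology. Since $Z^{\mathrm{rs}}$ is smooth, the weight $j$ part of $H^j(Z^{\mathrm{rs}})$ is therefore spanned by cycle classes. By \cite[4.1.1]{D1} it maps onto the monodromy invariants in $H^j(Y\times Y)$, and these include the endomorphisms in question.
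\end{proof}

It follows that every subrepresentation of $H^i(Y,\mathbf C)$ is the sum of its Hodge components, and that isomorphic subrepresentations have the same Hodge numbers.

\subsection{Proof of part (a) of the main theorem}\label{parta}
Every simple root takes the value $0$ or $1$ on $h$. So $\mathfrak v$ contains the sum of the two nilpotent members of a principal $\mathfrak{sl}(2)$-triple built from the simple root vectors. This sum is regular semisimple. By \ref{hess} the variety $Y(\xi)$ is therefore non-empty and smooth for all $\xi\in\prs$.

Let $R_{\mathfrak k}$ be the set of roots in $\mathfrak k$ with $\alpha(h)\ge1$, and $R_{\mathfrak p}$ the set of roots in $\mathfrak p$ with $\alpha(h)\geq2$. Then $\dim Y(\xi)=|R_{\mathfrak k}|-|R_{\mathfrak p}|$. By adjunction, the relative canonical bundle of $\pi$ is the $K$-equivariant line bundle attached to the character $-\chi$ of $Q$, where
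\[
\chi=\sum_{\alpha\in R_{\mathfrak p}}\alpha-\sum_{\alpha\in R_{\mathfrak k}}\alpha .
\]

Let $\varepsilon_1,\varepsilon_2,\dots$ be the weights of the defining representation in their usual order. Put $h_i=\varepsilon_i(h)$, and define $i^*$ by reversing the order, so that $\varepsilon_{i^*}=-\varepsilon_i$. There are signs $\tau_i$ such that the root $\varepsilon_i-\varepsilon_j$ is in $\mathfrak k$ exactly when $\tau_i=\tau_j$. They alternate, except that for $SO(2n)$ the two middle signs agree. We take $\tau_1=1$. Let $\sigma_a$ be the sum of the $\tau_i$ with $h_i=a$. For $Sp(2n)$ and $SO(2n)$ all $\sigma_a$ vanish; here we use that $n$ is even in the second case. For $SO(2n+1)$ we have $\sigma_a=(-1)^{m-a}$ for $|a|\le m$.

Each root occurs twice among the $\varepsilon_i-\varepsilon_j$, apart from the pairs $(i,i^*)$. For $h_i>0$ such a pair gives an element of $R_{\mathfrak p}$ in the symplectic case. In the orthogonal case it has $\tau_i=\tau_{i^*}$ and gives no root. Let $J$ be the set of pairs with $h_i=h_j+1$ and $\tau_i\ne\tau_j$. In all cases we get
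\begin{align}
2\chi&=-\sum_{h_i>h_j}\tau_i\tau_j(\varepsilon_i-\varepsilon_j)-\sum_{(i,j)\in J}(\varepsilon_i-\varepsilon_j)+\sum_i\sgn(h_i)\,\varepsilon_i,\label{chi}\\
2\dim Y(\xi)&=\sum_{h_i>h_j}\tau_i\tau_j+|J|-\sum_{a\geq1}e_a.\label{dim}
\end{align}

Fix $i$, put $a=h_i$, and let $\nu_b$ be the number of $j$ with $h_j=b$ and $\tau_j=-\tau_i$. The coefficient of $\varepsilon_i$ in \eqref{chi} is
\[
-\tau_i\Bigl(\sum_{b<a}\sigma_b-\sum_{b>a}\sigma_b\Bigr)-(\nu_{a-1}-\nu_{a+1})+\sgn(a).
\]
The two sums of $\sigma_b$ are equal. For $0<a<m$ we have $e_{a-1}=e_{a+1}+2$ and $\sigma_{a-1}=\sigma_{a+1}$, so $\nu_{a-1}-\nu_{a+1}=1$. For $a=m$ the same holds by inspection. Since $\nu_{-b}=\nu_b$, the coefficient vanishes for every $a$. Thus $\chi=0$, and the relative canonical bundle is equivariantly trivial. In particular $Y(\xi)$ carries a nowhere vanishing top form \emph{invariant under $I$}.

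In \eqref{dim} the first two terms are $0$ and $\sum_{a\ge1}e_ae_{a-1}$ for $Sp(2n)$ and $SO(2n)$. They are $-m$ and $m+\sum_{a\ge1}e_ae_{a-1}$ for $SO(2n+1)$. Either way
\[
2\dim Y(\xi)=\sum_{a=1}^me_a(e_{a-1}-1)=1\cdot2+2\cdot3+\dots+(r-2)(r-1)=2\binom r3 .
\]

Finally put $N=s-\frac12\ge2$. Choose $x'$ congruent to $x+Nh$ modulo the coroot lattice, with $|\alpha(x')|\le1$ for all roots $\alpha$. Then $\lambda=x+Nh-x'$ lies in the coroot lattice, and $y=\lambda-x$ equals $Nh-x'$. For a root in $\mathfrak p$ we have $\alpha(x')=\pm\frac12$, so $\alpha(y)\ge-s$ if and only if $\alpha(h)\ge-1$. For a root in $\mathfrak k$, $\alpha(h)<0$ implies $\alpha(y)<0$, so $Q_y\subset Q_h$. Hence $Y_\lambda$ is the inverse image of $Y(\xi)$ under $K/Q_y\to K/Q_h$. This proves (a).

\subsection{Proof of parts (b) and (c)}\label{partbc}
Write $Y=Y(\xi)$. The invariant top form shows that $H^d(Y,\mathbf C)^I$ has a non-zero $(d,0)$-part. By \ref{cycles} some irreducible summand $D$ has $D^{d,0}\ne0$. Since $\overline D\cong D$, we also have $D^{0,d}\ne0$. Moreover $D^{d-1,1}\neq0$, for otherwise Griffiths transversality would make $D^{d,0}$ a proper flat subbundle.

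By the theorem of the fixed part \cite[7.22]{Sch}, an isomorphism between irreducible variations of Hodge structure preserves the bigrading up to a shift. So case (i) of Theorem \ref{dich} would give $d\le n/2$. But $d=n(r-2)/3>n/2$. Thus case (ii) holds, which proves (b).

Let $H\subset H^d(Y,\mathbf Q)$ be the $D$-isotypic part. It is defined over $\mathbf Q$ by \ref{hecke}, and cut out by an algebraic correspondence by Lemma \ref{alg}. Over an algebraically closed field of coefficients write $H=D\otimes B$, with trivial monodromy on $B$. We will use the following observation twice.

\begin{lemma}\label{weight}
Let $\mathcal G\subset GL(H)$ be an algebraic group that contains $M$, commutes with $\End B$, and preserves the cup product up to scalars. Let $\mu$ be a cocharacter of $\mathcal G$ whose weights on $H$ are the integers $j$ with $D^{j,d-j}\neq0$. Then $\mu$ has the weight $d-1$ on the Lie algebra of $\mathcal G$.
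\end{lemma}
\begin{proof}
The group $\mathcal G$ lies in $GL(D)$. The cup product on $H$ is non-degenerate, and is the tensor product of the invariant form on $D$ with a form on $B$. So $\mathcal G$ scales the invariant form, and $\mu$ does so with weight $d$. Now $\mathfrak m$ is $\Sym^2D$ or $\bigwedge^2D$, twisted by the inverse of the similitude character. It therefore has the weight $d+(d-1)-d$.
\end{proof}

For very general $\xi$ the Mumford--Tate group of $H$ contains the connected group $M$ \cite[7.5]{D2}. It commutes with $\End B$ by Lemma \ref{alg}. So its Lie algebra has a non-zero component of type $(d-1,1-d)$.

Suppose that $H\in\mathcal C_k$. Then this Lie algebra is a subquotient of a sum of Hodge structures $\End H^i(Z)$ with $\dim Z\le k$. These have only types $(j,-j)$ with $|j|\le k$, so $k\ge d-1$. By (a) and \eqref{coh}, a Tate twist of $H$ is a summand of $H^*(X^u_0,\mathbf Q)$. This proves (c).

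\subsection{End of the proof of the main theorem}
Fix a prime $\ell$. The family $\pi$ is defined over $\mathbf Q$, and $\prs$ is open in an affine space. We apply Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Se}. For $\xi\in\prs(\mathbf Q)$ outside a thin set, it says that the image of the Galois group on $H^d(Y,\mathbf Q_\ell)$ is the whole image of the arithmetic fundamental group. In particular it contains the geometric monodromy. Fix such a $\xi$.

Suppose that a formula as in (d) holds for almost all primes that split completely in a number field $L$. Enlarge $L$ so that it is Galois over $\mathbf Q$ and the correspondences of Lemma \ref{alg} are defined over it. Then $H_\ell=H\otimes\mathbf Q_\ell$ is a representation of $\Gamma=\mathrm{Gal}(\overline{\mathbf Q}/L)$. The Zariski closure $\mathcal G$ of the image of $\Gamma$ still contains $M$, because $M$ is connected. Since $\mathcal G$ commutes with $\End B$, the representation $H_\ell$ is semisimple and isotypic.

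The Hodge--Tate comparison at a place above $\ell$ is compatible with algebraic correspondences \cite{Ts}. So the Hodge--Tate weights of $H_\ell$ are, up to the usual sign, the $j$ with $D^{j,d-j}\neq0$. The Hodge--Tate cocharacter takes values in $\mathcal G$ \cite{Sen}. By Lemma \ref{weight}, the Lie algebra of $\mathcal G$ has a Hodge--Tate weight of absolute value $d-1$.

Let $\mathcal T$ be the tensor category generated by the semisimplified $\ell$-adic cohomology of the smooth projective varieties over $L$ of dimension at most $d-2$. For an object of $\mathcal T$, the Lie algebra of the Zariski closure of $\Gamma$ is a subquotient of a sum of endomorphism spaces of generators. Its Hodge--Tate weights thus have absolute value at most $d-2$. We conclude that the irreducible constituent of $H_\ell$ is not in $\mathcal T$.

Let $\mathcal R$ be the Grothendieck ring, tensored with $\mathbf Q$, of the $\mathbf Q_\ell$-representations of $\Gamma$ that are unramified almost everywhere. Let $\mathcal R'$ be the subring spanned by $\mathcal T$. It is stable under Adams operations and under multiplication by $\mathbf L^{\pm1}$, where $\mathbf L=[\mathbf Q_\ell(-1)]$. By resolution of singularities it contains $\sum_j(-1)^j[H^j_c(Z_i)]$ for each $Z_i$. Tate twisting permutes freely the irreducible representations outside $\mathcal T$, so $\mathcal R/\mathcal R'$ is a free $\mathbf Q[\mathbf L^{\pm1}]$-module.

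By \eqref{count}, $O_p(\xi)$ is the trace of Frobenius on
\[
\Theta=\sum_\lambda\sum_j(-1)^j[H^j(Y_\lambda,\mathbf Q_\ell)(-a_\lambda)].
\]
The sign of an irreducible constituent here is determined by its weight, so there is no cancellation. By (a), a twist of $H_\ell$ occurs. Hence $\Theta\notin\mathcal R'$.

Now clear denominators in the supposed formula. The primes of $L$ of degree $1$ have density $1$, so Chebotarev's theorem gives $R(\mathbf L)\Theta\in\mathcal R'$ for some non-zero polynomial $R$. This contradicts the freeness of $\mathcal R/\mathcal R'$, and Theorem \ref{main} is proved.

\subsection{Proof of the corollary}
Let $G'$ be a simple group with a Levi subgroup $L'$ whose derived Lie algebra is the algebra $\mathfrak g$ of Theorem \ref{main}. Take $u$ as in part (c). Take $z$ in the center of the Lie algebra of $L'$, over $\mathbf C$, such that no root outside $L'$ vanishes on $z$. All these roots then have valuation $0$ on $u+z$. (In the notation of \cite{GKM1}, all the integers $n(u+z,P,P')$ vanish.) By \cite[\S5]{KL}, the affine Springer fiber of $u+z$ for $G'$ coincides with the one for $L'$.

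The part of the latter in the neutral component of the Grassmannian of $L'$ is $X^u_0$. So the fiber for $G'$ has a projective connected component whose cohomology is not in $\mathcal C_{d-2}$.

For a classical group of rank $l$, take the largest $r$ with $\binom r2\le l$, requiring $r\equiv0,1\pmod4$ in type $D$. Then $\binom r3\sim\frac{\sqrt2}3l^{3/2}$, which gives the first assertion. For the second take $r=4$, and note that every simple group of rank at least $7$ outside type $A$ has a Levi subgroup of type $B_6$, $C_6$ or $D_6$.

\end{document}
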